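# Every Asplund space has C¹ bump functions and C¹ partitions of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that a Banach space is Asplund if and only if it has a Lipschitz $C^1$ bump function, if and only if it has $C^1$ partitions of unity. The same construction shows that a Banach space has a Lipschitz Gâteaux differentiable bump exactly when its dual ball is weak\* fragmentable. We also characterize the renorming-stable ball-covering property of Liu, Shen and Smith, and answer their question about it for separable scattered compacta.

## 1. Introduction

All Banach spaces are real and non-zero, and compact spaces are Hausdorff. A Banach space is *Asplund* if every continuous convex function on it is Fréchet differentiable on a dense $G_\delta$ set. A *bump* is a non-zero real function with bounded support, and $C^1$ means continuously Fréchet differentiable. A space *has smooth partitions of unity* if every open cover has a subordinate locally finite partition of unity by smooth functions.

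Liu, Shen and Smith [LSS] study the Asplund spaces $C(K)$, with $K$ scattered, and ask how badly they can fail to be smooth. Behind such questions lie two classical problems (see [DGZ1], [H2], [HH]).

1. Does every Asplund space have a $C^1$ bump?
2. Does every space with a $C^1$ bump have $C^1$ partitions of unity?

**Previous results.** Ekeland and Lebourg [EL] proved that a space with a Fréchet differentiable bump is Asplund. The converse was known for special classes, usually through a Fréchet smooth renorming. These include weakly countably determined Asplund spaces, $C(K)$ for $K$ of countable height (see [DGZ1]), and $C(K)$ for ordinal intervals [Ta].

Renorming cannot work in general, because Haydon [H1] found an Asplund space with no Gâteaux smooth norm. His example is a space $C_0(T)$ over a tree, and he later showed that all such spaces have smooth bumps and partitions of unity [H3]. Problem 1 remained open even for the Kunen and Brech–Koszmider spaces [BK]. The latter is Example 3.7 of [LSS].

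Problem 2 had positive answers for several classes, including separable spaces [BF], reflexive spaces [To], weakly countably determined spaces (see [DGZ1, Chapter VIII]) and $C(K)$-spaces [HH].

We solve both problems.

**Theorem A.** *For a Banach space $X$ the following are equivalent.*

- (a) *$X$ is Asplund.*
- (b) *$X$ has a Fréchet differentiable bump.*
- (c) *$X$ has a Lipschitz $C^1$ bump.*
- (d) *Every continuous sublinear function on $X$ is a uniform limit on $X$ of Lipschitz $C^1$ functions.*
- (e) *$X$ has $C^1$ partitions of unity.*
- (f) *Every continuous map from $X$ into a Banach space is a uniform limit of $C^1$ maps.*

In particular, $C(K)$ has all these properties for every scattered compact $K$. By the known stability of the Asplund class [NP], having a $C^1$ bump passes to quotients and is a three-space property. The smooth variational principle of Deville, Godefroy and Zizler [DGZ2], whose hypothesis is a Lipschitz Fréchet differentiable bump, holds in every Asplund space.

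A passing remark in [S] reports a consistent counterexample to Problem 1. I have not seen a proof of that claim, and the later books [HJ] and [GMZ] treat the problem as open. Theorem A is incompatible with such an example.

A topological space is *fragmented* by a metric $\rho$ if each of its non-empty subsets has non-empty relatively open subsets of arbitrarily small $\rho$-diameter. It is *fragmentable* if some metric fragments it. Namioka and Phelps [NP] showed that $X$ is Asplund if and only if $(B_{X^*},w^*)$ is fragmented by the norm. Extending work of Ribarska [R], Fosgerau [F] showed that $(X^*,w^*)$ is fragmentable if $X$ has a Lipschitz Gâteaux differentiable bump; see also [K]. We prove the converse.

**Theorem B.** *A Banach space $X$ has a Lipschitz Gâteaux differentiable bump if and only if $(B_{X^*},w^*)$ is fragmentable. In that case $X$ has locally Lipschitz, Gâteaux differentiable partitions of unity.*

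Our last result concerns the main subject of [LSS]. A norm has the *ball-covering property* (BCP) if its unit sphere is covered by countably many open balls that miss the origin. A space has the *RBCP* if every equivalent norm has the BCP. It was known that spaces containing $\ell_1(\omega_1)$ fail the RBCP [CLL, AMR], and that Gâteaux differentiability spaces with the countable separation property have it [LSS, Theorem 2.2].

**Theorem C.** *A Banach space has the RBCP if and only if it contains no basic sequence of length $\omega_1$. There is, in ZFC, a separable scattered compact space $K$ such that $C(K)$ fails the RBCP.*

The second assertion answers [LSS, Problem 4.2].

**The idea.** We peel a weak\* compact set of functionals into small pieces. At each point $x$, the support function drops strictly when some piece is removed. We take a smoothed maximum over the pieces, giving a small bonus to those at which a drop occurs. This device comes from Talagrand [Ta] and Haydon [H2].

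The obstacle is that a drop is a difference of support functions, so it is no smoother than the function we started with. We therefore smooth *all* support functions simultaneously, each in terms of the smoothed versions of the others. (Haydon [H3, Proposition 1.3] uses a fixed point in a similar way to define locally uniformly rotund norms.) The new point is that each bonus can be much smaller than the drop it detects. The worst failure of differentiability in the whole system is then at most one ninth of itself, and so it is zero.

## 2. Two elementary lemmas

Write $t_+=\max\{t,0\}$, and let $B(x,\delta)$ denote an open ball.

**Lemma 1.** *Let $\mu$ be an ordinal and let $(q_\alpha)_{\alpha\le\mu}$ be $1$-Lipschitz real functions on $X$, with $q_\beta\le q_\alpha$ whenever $\alpha\le\beta$. For each $c>0$, the family*
$$\{x: q_\alpha(x)-q_{\alpha+1}(x)>c\},\qquad \alpha<\mu,$$
*is locally finite.*

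*Proof.* If the set with index $\alpha$ meets $B(x,c/4)$, then $q_\alpha(x)-q_{\alpha+1}(x)>c/2$. Any finite sum of these differences over distinct indices is at most $q_0(x)-q_\mu(x)$. So only finitely many indices occur. ∎

Next we measure the failure of differentiability. For a Lipschitz function $g:X\to\mathbb R$, put
$$\Delta g(y,t,e)=\frac{g(y+te)-g(y)}{t}.$$
For $x\in X$ and non-empty $E\subseteq B_X$, define
$$\kappa_{x,E}(g)=\lim_{\delta\downarrow0}\ \sup\big\{|\Delta g(y,t,e)-\Delta g(y',t',e)| : e\in E,\ y,y'\in B(x,\delta),\ t,t'\in(0,\delta)\big\}.$$
This is a seminorm in $g$. It is at most twice the Lipschitz constant of $g$ on any neighbourhood of $x$.

**Lemma 2.** *Let $g,g_1,\dots,g_k$ be Lipschitz functions on $X$.*

(i) *If $g=\Phi(g_1,\dots,g_k)$ near $x$, where $\Phi\in C^1(\mathbb R^k)$, and $\lambda_j=\partial_j\Phi(g_1(x),\dots,g_k(x))$, then*
$$\kappa_{x,E}(g)\le\sum_j|\lambda_j|\,\kappa_{x,E}(g_j).$$

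(ii) *If $\kappa_{x,\{e\}}(g)=0$ for all $x\in X$ and $e\in B_X$, then $g$ is Gâteaux differentiable.*

(iii) *If $\kappa_{x,B_X}(g)=0$ for all $x\in X$, then $g$ is $C^1$.*

*Proof.* (i) Since $\Phi'$ is continuous, the Lipschitz constant of $g-\sum_j\lambda_jg_j$ on $B(x,\delta)$ tends to $0$ with $\delta$. So the seminorm vanishes on this difference.

(ii) The limit
$$\ell_x(e)=\lim_{y\to x,\ t\downarrow0}\Delta g(y,t,e)$$
exists for $e\in B_X$, and hence for all $e$ by scaling. It is positively homogeneous in $e$, and $|\ell_x(e)|\le\operatorname{Lip}(g)\|e\|$. It is additive because
$$\Delta g(y,t,e+e')=\Delta g(y+te',t,e)+\Delta g(y,t,e').$$
Thus $\ell_x\in X^*$ is the Gâteaux derivative of $g$ at $x$.

(iii) Given $x$ and $\varepsilon>0$, there is $\delta>0$ such that $|\Delta g(y,t,e)-\ell_x(e)|\le\varepsilon$ for all $e\in B_X$, $y\in B(x,\delta)$ and $0<t<\delta$. Taking $y=x$ gives Fréchet differentiability. Letting $t\downarrow0$ gives $\|\ell_y-\ell_x\|\le\varepsilon$. ∎

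## 3. Smoothing all support functions at once

Subsets of $X^*$ carry the weak\* topology. Let $\mathcal K$ be the set of non-empty compact subsets of $B_{X^*}$. For $K\in\mathcal K$, let
$$h_K(x)=\max_{f\in K}f(x).$$
This function is sublinear and $1$-Lipschitz. For integers $n\ge1$, put
$$s_n=10^{-n},\qquad r_n=s_n^2.$$

Call a family $v=(v_{K,n})_{K\in\mathcal K,\,n\ge1}$ of real functions on $X$ *admissible* if, for all $K$, $n$ and all $x,e\in X$,
$$h_K(x)\le v_{K,n}(x)\le h_K(x)+r_n,\tag{1}$$
$$v_{K,n}(x+e)-v_{K,n}(x)\le h_K(e)+s_n\|e\|.\tag{2}$$
By (2), every member of an admissible family is $1.1$-Lipschitz. The family $v_{K,n}=h_K$ is admissible.

**Theorem 3.** *Suppose that $B_{X^*}$ is fragmented by a metric $\rho$. Then there is an admissible family of Gâteaux differentiable functions. If $\rho$ is the norm metric, there is an admissible family of $C^1$ functions.*

*Proof.*

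### Step 1. Peeling

For each pair $(K,n)$ we fix the following decomposition once and for all. Its dependence on $(K,n)$ is suppressed in the notation.

Put $K_0=K$. If $K_\alpha\neq\emptyset$, it has a non-empty relatively open subset of $\rho$-diameter at most $1/n$. By regularity, that subset contains the closure $L_\alpha$ of a non-empty relatively open set $U_\alpha\subseteq K_\alpha$. Put $K_{\alpha+1}=K_\alpha\setminus U_\alpha$, and take intersections at limit ordinals.

The compact sets $K_\alpha$ decrease strictly until they become empty. By compactness, the first empty one has a successor index $\mu+1$. Thus, for $\alpha\le\mu$,
$$K_\alpha,L_\alpha\in\mathcal K,\qquad K_\alpha\setminus K_{\alpha+1}\subseteq L_\alpha\subseteq K_\alpha,\qquad \operatorname{diam}_\rho L_\alpha\le1/n.$$

The decomposition has the following property.

**(P)** *For each $x\in X$ there is $\alpha\le\mu$ such that $h_{L_\alpha}(x)=h_K(x)$, and either $\alpha=\mu$ or $h_{K_{\alpha+1}}(x)<h_K(x)$.*

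Indeed, the set $A=\{f\in K:f(x)=h_K(x)\}$ is compact and non-empty. By compactness, the least $\beta$ with $A\cap K_\beta=\emptyset$ is a successor $\alpha+1$. Then $A$ meets $L_\alpha$ and misses the compact set $K_{\alpha+1}$, which gives (P).

### Step 2. The equation

Fix $\chi\in C^1(\mathbb R)$ with $0\le\chi'\le1$, with $\chi=0$ on $(-\infty,1]$, and with $\chi=1$ on $[3,\infty)$.

Let $v$ be admissible and fix $(K,n)$. For $\alpha\le\mu$ and $m>n$, define
$$z_{\alpha,m}=v_{L_\alpha,m}-r_m+3r_m\,\chi\!\left(\frac{v_{L_\alpha,m}-v_{K_{\alpha+1},m}}{s_m}\right).\tag{3}$$
When $\alpha=\mu$, the factor $\chi(\cdots)$ is defined to be $1$. We shall use repeatedly that the derivative of $t\mapsto3r_m\chi(t/s_m)$ lies in $[0,3s_m]$, and that $10s_m\le s_n$.

These functions have three properties.

**(Z1)** *$z_{\alpha,m}\le h_K+3r_m$.*

This holds because $v_{L_\alpha,m}-r_m\le h_{L_\alpha}\le h_K$.

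**(Z2)** *For each $x$ there is $(\alpha,m)$ with $z_{\alpha,m}(x)\ge h_K(x)+2r_m$.*

Take $\alpha$ from (P). If $\alpha<\mu$, then for all large $m$,
$$v_{L_\alpha,m}(x)-v_{K_{\alpha+1},m}(x)\ge h_K(x)-h_{K_{\alpha+1}}(x)-r_m\ge3s_m.$$
So, whether or not $\alpha=\mu$, the $\chi$-factor at $x$ equals $1$ for large $m$. Since $v_{L_\alpha,m}(x)\ge h_K(x)$, (Z2) follows.

**(Z3)** *For each $\eta>0$, the family of sets $\{z_{\alpha,m}>h_K+\eta\}$, indexed by $(\alpha,m)$, is locally finite.*

By (Z1), only finitely many $m$ give non-empty sets. Fix such an $m$. If $\alpha<\mu$ and $z_{\alpha,m}(x)>h_K(x)$, then the $\chi$-factor at $x$ is positive. Hence
$$h_{K_\alpha}(x)-h_{K_{\alpha+1}}(x)\ge v_{L_\alpha,m}(x)-r_m-v_{K_{\alpha+1},m}(x)>s_m-r_m>0.$$
Lemma 1, applied to $q_\alpha=h_{K_\alpha}$, now gives (Z3).

Consider
$$F(x,t)=\sum_{m>n}\ \sum_{\alpha\le\mu}r_m^{-2}\big(z_{\alpha,m}(x)-t\big)_+^2\ \in[0,\infty].$$
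This is non-increasing in $t\in\mathbb R$. By (Z3), for fixed $x$ it is a finite sum on each interval $[h_K(x)+\eta,\infty)$. So on $(h_K(x),\infty)$ it is finite and continuous, and strictly decreasing as long as it is positive.

By (Z2), $F(x,h_K(x)+r_m)\ge1$ for some $m$. By (Z1), $F(x,h_K(x)+3r_{n+1})=0$. Hence there is a unique number $w(x)$ with
$$F(x,w(x))=1,\tag{4}$$
and it satisfies
$$h_K(x)<w(x)<h_K(x)+3r_{n+1}<h_K(x)+r_n.\tag{5}$$
Moreover, $F(x,t)\le1$ if and only if $t\ge w(x)$. Define $(Tv)_{K,n}=w$.

We need a comparison rule. Let $\tilde v$ be another admissible family, with associated functions $\tilde z_{\alpha,m}$, $\tilde F$ and $\tilde w$ for the same $(K,n)$. For $x,\tilde x\in X$ and $c\in\mathbb R$,
$$\tilde z_{\alpha,m}(\tilde x)\le z_{\alpha,m}(x)+c\ \text{ for all }(\alpha,m)\quad\Longrightarrow\quad\tilde w(\tilde x)\le w(x)+c.\tag{6}$$
Indeed, the hypothesis gives $\tilde F(\tilde x,w(x)+c)\le F(x,w(x))=1$.

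### Step 3. The fixed point

The family $Tv$ satisfies (1), by (5). By (2) and (3),
$$z_{\alpha,m}(x+e)-z_{\alpha,m}(x)\le h_{L_\alpha}(e)+s_m\|e\|+3s_m\cdot2.2\,\|e\|\le h_K(e)+s_n\|e\|.$$
So $Tv$ satisfies (2), by (6). Thus $T$ maps the set of admissible families into itself.

On this set define
$$d(v,\tilde v)=\sup_{K,n,x}4^n\,|v_{K,n}(x)-\tilde v_{K,n}(x)|.$$
This is finite by (1). The metric $d$ is complete, since (1) and (2) are preserved by pointwise limits. For $m>n$, (3) gives
$$|z_{\alpha,m}-\tilde z_{\alpha,m}|\le(1+6s_m)\,4^{-m}d(v,\tilde v)\le\tfrac12\,4^{-n}d(v,\tilde v).$$
By (6), $d(Tv,T\tilde v)\le\frac12d(v,\tilde v)$. Banach's fixed point theorem gives an admissible family $u$ with $Tu=u$.

From now on the functions $z_{\alpha,m}$ are formed from $u$.

### Step 4. The fixed point is smooth

Fix $x\in X$. Let $E=\{e\}$ for some $e\in B_X$ or, if $\rho$ is the norm metric, let $E=B_X$. Write $\kappa=\kappa_{x,E}$ and put
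$$W=\sup_{K,n}\kappa(u_{K,n})\le2.2.$$
By Lemma 2, it suffices to prove that $W=0$.

**Claim.** *For every $(K,n)$ there are $L\in\mathcal K$ and $m>n$ such that*
$$L\subseteq K,\qquad\operatorname{diam}_\rho L\le1/n,\qquad\kappa(u_{K,n})\le\kappa(u_{L,m})+s_nW.\tag{7}$$

By the first inequality in (5) and continuity, there is $\eta>0$ such that $u_{K,n}>h_K+\eta$ near $x$. By (Z3), there are then a neighbourhood of $x$ and a finite set $J$ of indices such that, on this neighbourhood, all terms of (4) with index outside $J$ vanish. Hence
$$u_{K,n}=M\big((z_{\alpha,m})_{(\alpha,m)\in J}\big)\quad\text{near }x,$$
where $M(\xi)$, for $\xi\in\mathbb R^J$, is the unique solution $t$ of
$$\sum_{(\alpha,m)\in J}r_m^{-2}(\xi_{\alpha,m}-t)_+^2=1.$$

The left side is $C^1$ in $(\xi,t)$, and its $t$-derivative is non-zero at every solution. By the implicit function theorem, $M$ is $C^1$ and
$$\partial_{\alpha,m}M(\xi)=\frac{r_m^{-2}(\xi_{\alpha,m}-M(\xi))_+}{\sum_{(\beta,k)\in J}r_k^{-2}(\xi_{\beta,k}-M(\xi))_+}.$$
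These partial derivatives are non-negative and have sum $1$. By Lemma 2(i), there is $(\alpha,m)\in J$ with $\kappa(u_{K,n})\le\kappa(z_{\alpha,m})$. Applying Lemma 2(i) to (3) gives
$$\kappa(z_{\alpha,m})\le(1+3s_m)\,\kappa(u_{L_\alpha,m})+3s_mW\le\kappa(u_{L_\alpha,m})+s_nW.$$
This proves the claim, with $L=L_\alpha$.

Start from any pair $(K^0,n_0)$ and apply the claim repeatedly. We obtain sets $K^0\supseteq K^1\supseteq\cdots$ in $\mathcal K$ and integers $n_0<n_1<\cdots$ with $\operatorname{diam}_\rho K^j\to0$. Since $\sum_{n\ge1}s_n=1/9$,
$$\kappa(u_{K^0,n_0})\le\kappa(u_{K^j,n_j})+W/9\qquad\text{for all }j.\tag{8}$$

By (2), for $e\in B_X$ and $t>0$, every quotient $\Delta u_{K,n}(y,t,e)$ lies in the interval $[-h_K(-e)-s_n,\ h_K(e)+s_n]$. Therefore
$$\kappa(u_{K^j,n_j})\le\sup_{e\in E}\big(h_{K^j}(e)+h_{K^j}(-e)\big)+2s_{n_j}.\tag{9}$$

The right side of (9) tends to $0$ in both cases.

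- If $\rho$ is the norm metric and $E=B_X$, the supremum is the norm diameter of $K^j$.
- If $E=\{e\}$, note that $\bigcap_jK^j$ is non-empty and has $\rho$-diameter $0$, so it is a single point $f$. By compactness, $h_{K^j}(\pm e)\to\pm f(e)$.

So (8) gives $\kappa(u_{K^0,n_0})\le W/9$. The pair $(K^0,n_0)$ was arbitrary, so $W\le W/9$. Since $W$ is finite, $W=0$. ∎

## 4. Partitions of unity

In the next proposition, "smooth" may mean either $C^k$ for a fixed $1\le k\le\infty$, or locally Lipschitz and Gâteaux differentiable. Each of these classes is preserved by translations, by locally finite sums, and by composition with $C^\infty$ functions of finitely many variables.

**Proposition 4.** *If every continuous seminorm on $X$ is a uniform limit of smooth functions, then $X$ has smooth partitions of unity.*

*Proof.* Well-order $X$ as $\{e_\alpha:\alpha<\nu\}$. For $\alpha\le\nu$, put
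$$Y_\alpha=\operatorname{span}\{e_\beta:\beta<\alpha\},\qquad q_\alpha=\operatorname{dist}(\cdot,Y_\alpha).$$
These $1$-Lipschitz seminorms decrease from $q_0=\|\cdot\|$ to $q_\nu=0$, and $q_\lambda=\inf_{\alpha<\lambda}q_\alpha$ at limit ordinals. For $\alpha<\nu$, put $d_\alpha=q_\alpha-q_{\alpha+1}$.

**A finite expansion.** We claim that for every $x\in X$ and $\varepsilon>0$ there are $l\ge0$, ordinals $\alpha_1,\dots,\alpha_l<\nu$ and rationals $t_1,\dots,t_l$ such that, with $a_j=\sum_{i\le j}t_ie_{\alpha_i}$ and $a_0=0$,
$$d_{\alpha_j}(x-a_{j-1})>0\quad(1\le j\le l),\qquad\|x-a_l\|<\varepsilon.\tag{10}$$

We use induction on the least ordinal $\gamma(x)$ with $q_{\gamma(x)}(x)<\varepsilon$. If $\gamma(x)=0$, take $l=0$. Otherwise $\gamma(x)$ is a successor $\alpha+1$. Then $q_\alpha(x)\ge\varepsilon>q_{\alpha+1}(x)$, so $d_\alpha(x)>0$. Since $Y_{\alpha+1}=Y_\alpha+\mathbb Re_\alpha$, there is a rational $t$ with $q_\alpha(x-te_\alpha)<\varepsilon$. Thus $\gamma(x-te_\alpha)<\gamma(x)$. Put $\alpha_1=\alpha$ and $t_1=t$, and apply the induction hypothesis to $x-te_\alpha$.

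**Countably many locally finite families.** Approximate $d_\alpha$ and $\|\cdot\|$ by smooth functions, and compose with suitable functions on $\mathbb R$. For $c,\varepsilon>0$ this gives smooth functions $g_{\alpha,c},b_\varepsilon:X\to[0,1]$ such that

- $g_{\alpha,c}=1$ on $\{d_\alpha>2c\}$ and $g_{\alpha,c}=0$ on $\{d_\alpha\le c\}$;
- $b_\varepsilon=1$ on $B(0,\varepsilon)$ and $b_\varepsilon=0$ outside $B(0,2\varepsilon)$.

By Lemma 1, for fixed $c$ the supports of the functions $g_{\alpha,c}$ form a locally finite family.

A *type* is a finite tuple $\tau=(\varepsilon,c,t_1,\dots,t_l)$ of rationals with $\varepsilon,c>0$ and $l\ge 0$. For a type $\tau$ and $\bar\alpha=(\alpha_1,\dots,\alpha_l)\in\nu^l$, define $a_j$ as above and put
$$\varphi_{\tau,\bar\alpha}(x)=b_\varepsilon(x-a_l)\prod_{j=1}^lg_{\alpha_j,c}(x-a_{j-1}).$$

For fixed $\tau$, the supports of these functions form a locally finite family. Indeed, near a given point only finitely many $\alpha_1$ give a non-zero factor for $j=1$. Each of these determines $a_1$. So on a smaller neighbourhood only finitely many pairs $(\alpha_1,\alpha_2)$ give non-zero factors for $j=1,2$. Continuing for $l$ steps proves the assertion.

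**The partition.** The rest is a standard argument (compare [To]). Let $\mathcal U$ be an open cover of $X$. Keep only those pairs $(\tau,\bar\alpha)$ for which the closed ball of radius $2\varepsilon$ about $a_l$ lies in a member of $\mathcal U$.

Every $x$ has a neighbourhood on which some kept function equals $1$. To see this, choose a rational $\varepsilon>0$ such that $B(x,3\varepsilon)$ lies in a member of $\mathcal U$. Apply (10), and choose a rational $c>0$ with $2c<d_{\alpha_j}(x-a_{j-1})$ for all $j$.

Enumerate the types as $\tau_1,\tau_2,\dots$, and let $\Phi_n$ be the sum of the kept functions of type $\tau_n$. Each $\Phi_n$ is smooth. Choose a non-negative $\zeta\in C^\infty(\mathbb R)$ with $\zeta(0)=1$ and $\zeta=0$ on $[1,\infty)$. For kept pairs, put
$$\psi_{n,\bar\alpha}=\varphi_{\tau_n,\bar\alpha}\prod_{j<n}\zeta(\Phi_j).$$

Each point has a neighbourhood on which some $\Phi_j\ge1$, and there $\psi_{n,\bar\alpha}=0$ for all $n>j$. So the supports of all the $\psi_{n,\bar\alpha}$ form a locally finite family, and their sum $\Psi$ is smooth. If $n$ is least with $\Phi_n(x)>0$, then $\Psi(x)\ge\Phi_n(x)>0$. The functions $\psi_{n,\bar\alpha}/\Psi$ form the required partition of unity. ∎

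**Proof of Theorem A.**

(a)⇒(d). By the Hahn–Banach theorem, every continuous sublinear function is a positive multiple of some $h_K$ with $K\in\mathcal K$. By [NP], the norm fragments $B_{X^*}$. Apply Theorem 3.

(d)⇒(c) and (f)⇒(b). If $u$ is $C^1$ and $|u(x)-\|x\||\le1$ for all $x$, then $1-\chi\circ u$ is a $C^1$ bump. It is Lipschitz if $u$ is.

(c)⇒(b) is trivial, (b)⇒(a) is [EL], and (d)⇒(e) is Proposition 4.

(e)⇒(f). Let $G$ be continuous and $\varepsilon>0$. Take a $C^1$ partition of unity $(\psi_i)$ subordinate to a cover by open sets on which $G$ oscillates by at most $\varepsilon$. Discard any zero functions and choose $x_i\in\operatorname{supp}\psi_i$. Then $\sum_i\psi_iG(x_i)$ is $C^1$ and within $\varepsilon$ of $G$. ∎

**Proof of Theorem B.** Necessity of fragmentability is Fosgerau's theorem [F, K]. Conversely, if $B_{X^*}$ is fragmentable, Theorem 3 shows that every continuous seminorm is a uniform limit of Lipschitz Gâteaux differentiable functions. As above, $1-\chi\circ u$ gives the bump, and Proposition 4 gives the partitions of unity. ∎

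## 5. The renorming-stable ball-covering property

This section proves Theorem C and is independent of Sections 2–4. A family $(e_\alpha)_{\alpha<\omega_1}$ of non-zero vectors is a *basic sequence* if there is a constant $C$ such that
$$\Big\|\sum_{\alpha<\beta}c_\alpha e_\alpha\Big\|\le C\Big\|\sum_{\alpha<\omega_1}c_\alpha e_\alpha\Big\|\tag{11}$$
for all $\beta<\omega_1$ and all finitely supported families of scalars $(c_\alpha)$.

### The characterization

We use a known reformulation (compare [MPSS]). A norm $N$ fails the BCP if and only if the following holds.

**(O)** *For every separable subspace $E$ there is $y\neq0$ with $N(x+ty)\ge N(x)$ for all $x\in E$ and $t\in\mathbb R$.*

Indeed, suppose (O) holds, and take countably many balls missing $0$. Apply (O) to the span of their centres. Then $y/N(y)$ lies in none of the balls.

Conversely, suppose the BCP fails. As $x$ runs over a countable dense subset of $E\setminus\{0\}$, the open $N$-balls with centre $x$ and radius $N(x)$ all miss some $y$ with $N(y)=1$. By density, $N(x-y)\ge N(x)$ for all $x\in E$. Homogeneity gives (O).

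Now suppose that some equivalent norm $N$ fails the BCP. Choose $e_\alpha$ recursively by applying (O) to $\operatorname{span}\{e_\beta:\beta<\alpha\}$. Deleting the last term of a finite linear combination of these vectors does not increase $N$. So $(e_\alpha)_{\alpha<\omega_1}$ is basic.

Conversely, suppose (11) holds. Let $Z_\beta=\operatorname{span}\{e_\alpha:\alpha\ge\beta\}$ and define the seminorm
$$N(x)=\sup_{\beta<\omega_1}\operatorname{dist}(x,Z_\beta)\le\|x\|.$$
For $y\in Z_0$, taking $\beta$ beyond the support of $y$ in (11) gives $\|y\|\le CN(y)$. Hence, for $x\in X$ and $y\in Z_0$,
$$\|x\|\le\|x-y\|+CN(y)\le(1+C)\|x-y\|+CN(x).$$
Since $\operatorname{dist}(x,Z_0)\le N(x)$, we get $\|x\|\le(1+2C)N(x)$. So $N$ is an equivalent norm.

For each $x$, the non-decreasing function $\beta\mapsto\operatorname{dist}(x,Z_\beta)$ on $\omega_1$ is eventually constant. Given a separable subspace $E$, there is therefore one $\beta$ with $N=\operatorname{dist}(\cdot,Z_\beta)$ on a countable dense subset of $E$, and hence on all of $E$. For $x\in E$ and $t\in\mathbb R$,
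$$N(x+te_\beta)\ge\operatorname{dist}(x+te_\beta,Z_\beta)=N(x).$$
Thus (O) holds and $N$ fails the BCP. ∎

It follows that the RBCP passes to closed subspaces.

It also follows that the differentiability hypothesis in [LSS, Theorem 2.2] is unnecessary. The countable separation property says that every total subset of $X^*$ has a countable total subset. In the situation above, $\bigcup_\beta Z_\beta^\perp$ is total because $N$ is a norm, while each of its countable subsets annihilates some $e_\beta$. So the countable separation property alone implies the RBCP.

### The example

We use three standard facts: scattered compact spaces are zero-dimensional, their finite products are scattered, and their continuous Hausdorff images are scattered. We also use Parovičenko's ZFC theorem [P], in the following form: every non-empty compact space of weight at most $\aleph_1$ is the remainder of a compactification of the discrete space $\mathbb N$.

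Let $Q=\{0,1\}^{\omega_1}$. We first show that **every non-empty scattered compact $L\subseteq Q$ lies in a separable scattered compact subset of $Q$.**

Take a compactification $\mathbb N\cup L$ with remainder $L$. It is separable and scattered, and hence zero-dimensional. So each coordinate function $L\to\{0,1\}$ extends to a continuous $\{0,1\}$-valued function on it. Together these extensions give a continuous map $\mathbb N\cup L\to Q$ that is the identity on $L$. Its image is the required set.

For $s\in Q$ and $\beta\le\omega_1$, let $s|\beta\in Q$ agree with $s$ below $\beta$ and vanish elsewhere. The map $(s,\beta)\mapsto s|\beta$ is continuous on $Q\times[0,\omega_1]$, because each interval $(\alpha,\omega_1]$ is clopen. So the set of all truncations of members of a scattered compact subset of $Q$ is again scattered and compact.

Let $S_0$ consist of the constant function $1$. By the preceding two observations, we can choose separable scattered compact sets $S_k\subseteq Q$ recursively so that
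$$S_{k+1}\supseteq\{s|\beta:s\in S_k,\ \beta\le\omega_1\}.$$
Let $K$ be the one-point compactification of the disjoint union of the spaces $\{k\}\times S_k$, $k\ge0$. It is separable and scattered.

Define unit vectors $e_\alpha\in C(K)$ by $e_\alpha(k,s)=2^{-k}s(\alpha)$ and $e_\alpha(\infty)=0$. For finitely supported $(c_\alpha)$,
$$\sum_{\alpha<\beta}c_\alpha e_\alpha(k,s)=2\sum_{\alpha<\omega_1}c_\alpha e_\alpha(k+1,s|\beta).$$
So (11) holds with $C=2$, and $C(K)$ fails the RBCP. This completes the proof of Theorem C. ∎

## 6. What is not settled here

Our smoothing argument controls only first derivatives. For $k\ge2$ we do not decide whether a $C^k$ bump yields $C^k$ partitions of unity, although Proposition 4 reduces this to the approximation of seminorms.

We also do not settle [LSS, Problem 4.1], which asks for a separable scattered compact $K$, in ZFC, such that $C(K)$ has no Fréchet smooth *norm*. By Theorem A, any such space would still have $C^1$ bumps and partitions of unity.
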